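# Arnold's transversality hypothesis holds for membranes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, outside a set of infinite codimension, the Dirichlet eigenvalues of a smooth domain of $\mathbf R^d$, $d\ge2$, vary with the domain as the eigenvalues of a symmetric matrix vary with its entries. This establishes the transversality hypothesis formulated by Arnold in 1972, for all multiplicities and all finite symmetry groups. It follows that locally symmetric submanifolds of $\mathbf R^n$ lift to manifolds of domains away from the exceptional set, and we give their codimension.

**Contents**

1. Introduction
2. Preliminaries on membranes
3. Relations along manifolds of finite codimension
4. Spectral manifolds of membranes
5. Appendix: Three auxiliary lemmas

## 1 Introduction

Write $\mathbf S^n$ for the space of real symmetric $n\times n$ matrices, and $\lambda(X)\in\mathbf R^n$ for the eigenvalues of $X$ in non-increasing order. A constraint $\lambda(X)\in\mathcal M$ defines the *spectral set* $\lambda^{-1}(\mathcal M)$. The *transfer principle* describes how much of the structure of $\mathcal M$ this set inherits.

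For smooth structure, the answer is due to Daniilidis, Malick and Sendov. Let $\mathcal M\subset\mathbf R^n$ be a connected submanifold containing a non-increasing vector. It is *locally symmetric* if each of its points is the center of a ball $B$ such that $\mathcal M\cap B$ is preserved by every permutation of coordinates fixing a point of $\mathcal M\cap B$. Its *characteristic partition* $\{I_j^*\}$ groups the coordinates that coincide on all of $\mathcal M$.

**Theorem 1.1 (Spectral manifolds [4, Theorem 4.21 and Remark 4.22]).** *If $\mathcal M$ is a locally symmetric $C^\infty$ submanifold of $\mathbf R^n$, then $\lambda^{-1}(\mathcal M)$ is a $C^\infty$ submanifold of $\mathbf S^n$ of codimension*
$$c(\mathcal M)=n-\dim\mathcal M+\sum_j\binom{|I_j^*|}{2}.\tag{1.1}$$

If $\mathcal M$ only prescribes the multiplicities $m_1,m_2,\dots$, this is the count of von Neumann and Wigner,
$$\sum_l \frac{(m_l-1)(m_l+2)}{2}.\tag{1.2}$$
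So a double eigenvalue costs two parameters and a triple one costs five.

The transfer principle has since reached identifiability [3], self-concordance [14] and the UMD property [8]. In all these results the operator varies freely. In the eigenvalue problems of mechanics and design one controls much less, typically the shape of a body. This leads to the question:

*Do spectral manifolds remain manifolds, of the same codimension, when the matrix is replaced by a membrane with fixed boundary?*

For prescribed multiplicities, a positive answer is Arnold's *transversality hypothesis* [1], which he also stated for symmetric membranes.

Micheletti [12] and Uhlenbeck [18] proved that a generic domain has simple spectrum. The codimension two of a double eigenvalue is due to Lupo and Micheletti [10] and to Teytel [17]. Colin de Verdière [2] turned the hypothesis into a linear independence condition and showed that it can fail for special Riemannian metrics. For symmetric domains, generic irreducibility of the eigenspaces was proved for special classes of groups by Pereira [15] and, under Neumann conditions, by Marrocos and Pereira [11].

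The closest result to ours is that of Greilhuber and Kepplinger [6]. They proved that, when the *metric* of a manifold varies, the hypothesis fails only in infinite codimension. To our knowledge, the original problem, in which only the boundary moves, has remained open beyond a single double eigenvalue.

The obstruction for domains is a quadratic relation among the normal derivatives of eigenfunctions. It cannot be excluded by a local argument: on a flat piece of boundary, the normal derivative of a local solution of the Helmholtz equation can be any analytic function.

We prove, in every dimension $d\ge2$ and for every finite symmetry group:

- that the domains at which transversality fails, anywhere in the spectrum, form a set of infinite codimension (Theorem 4.1);
- that Arnold's count holds in generic families with any number of parameters, and that generic symmetric domains have irreducible eigenspaces (Theorem 4.2 and Corollary 4.3);
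- that, in the absence of symmetry, Theorem 1.1 holds for membranes with the same codimension (1.1) (Theorem 4.4).

The proof has three steps.

1. We describe the exceptional set by one analytic equation in $W^{2,p}$. It then suffices to exclude a relation that persists along a manifold of finite codimension.
2. In this topology, such a manifold contains domains with a flat piece of boundary. There the linearized relation has an explicit singularity, whose cancellation is an identity between Bessel functions (Proposition 3.2).
3. We separate the eigenvalues in this identity, by iteration if $d=2$ and by continuation along a complex isotropic line if $d\ge3$.

The idea of obtaining genericity from a linearization that cannot have finite rank is Henry's [7]. Analytic dependence on the domain is used for other generic properties in [16].

Section 2 sets up a matrix model for membranes. Section 3 contains the core of the argument, and Section 4 derives the main results. Three lemmas of a general nature are postponed to the appendix.

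## 2 Preliminaries on membranes

### 2.1 The space of membranes

Fix $d\ge2$, an exponent $p>d$, and a finite subgroup $G$ of the orthogonal group of $\mathbf R^d$, possibly trivial. Fix also a bounded, connected, $G$-invariant open set $\Omega$ with $C^\infty$ boundary.

A point of $\partial\Omega$ is *free* if its stabilizer in $G$ is trivial. Free points are dense in $\partial\Omega$. Indeed, an element $g\neq\mathrm{id}$ fixing an open piece of $\partial\Omega$ would be a reflection, and would exchange $\Omega$ with its exterior near that piece.

Let $\mathbf X$ be the separable Banach space of $G$-equivariant maps in $W^{2,p}(\Omega;\mathbf R^d)$. It embeds in $C^1(\overline\Omega;\mathbf R^d)$, and the subspace $\mathbf X^\infty$ of maps smooth on $\overline\Omega$ is dense in it.

A *membrane* is an element $h\in\mathbf X^\infty$ that embeds $\overline\Omega$, and $\mathcal E$ is the set of membranes. We write $\Omega_h=h(\Omega)$ and $\nu$ for its outer unit normal. The Dirichlet eigenvalues of $-\Delta$ on $\Omega_h$ are
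$$0<\mu_1(h)\le\mu_2(h)\le\cdots.$$
An integer $n$ is a *gap* of $h$ if $\mu_n(h)<\mu_{n+1}(h)$.

A submanifold of $\mathbf X$ of codimension $r$ is a nonempty set that is locally the zero set of a submersion into $\mathbf R^r$. "Analytic" means real analytic.

**Definition 2.1 (Codimension).** A set $\mathcal S\subset\mathcal E$ is a *manifold of codimension $r$ around $h$* if, near $h$, it is the trace on $\mathcal E$ of a submanifold of $\mathbf X$ of codimension $r$. It has *infinite codimension* if, for every $r$, it is contained in a countable union of analytic submanifolds of $\mathbf X$ of codimension $r$.

Let $T$ be a compact $k$-dimensional manifold, possibly with boundary. A *$k$-parameter family* is a smooth map $H:T\times\overline\Omega\to\mathbf R^d$ such that $H_t\in\mathcal E$ for all $t$. With the $C^\infty$ topology, these families form an open subset of a Fréchet space. A property is *generic* if it holds on a residual set.

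**Definition 2.2 (Relations and transversality).** Let $n$ be a gap of $h$. Choose an orthonormal basis $u_1,\dots,u_n$ of the sum of the eigenspaces of $\mu_1,\dots,\mu_n$. Let $A$ be the matrix of $-\Delta$ in this basis, and put $a=(\partial_\nu u_1,\dots,\partial_\nu u_n)$.

A *relation of order $n$* is a matrix $Q\in\mathbf S^n$ that commutes with $A$ and with the action of $G$, and satisfies
$$\langle Qa,a\rangle=0\quad\text{on }\partial\Omega_h .$$
The membrane $h$ is *transversal* if it has no nonzero relation of any order.

**Example 2.3 (Membranes that are not transversal).** Let $G$ be trivial. In the disc, any two radial eigenfunctions give a relation, because their normal derivatives are constant.

In the ball of $\mathbf R^4$, a single eigenvalue suffices. One eigenspace has the nine spherical harmonics of degree two among its normal derivatives, and their 45 products lie in the 35-dimensional space of quartic forms. An exceptional set is therefore unavoidable.

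### 2.2 A matrix model

For a Euclidean space $V$ on which $G$ acts, let $\mathbf S_G(V)$ be the space of symmetric endomorphisms commuting with $G$.

Fix $\bar h\in\mathcal E$ and a gap $n$ of $\bar h$. Let $V_1,\dots,V_L$ be the distinct eigenspaces of $\mu_1,\dots,\mu_n$. After choosing an orthonormal basis of each, we view
$$\mathbf D=\mathbf S_G(V_1)\times\dots\times\mathbf S_G(V_L)$$
as a space of block-diagonal matrices in $\mathbf S^n$. The next two lemmas are standard; compare [7, 9].

**Lemma 2.4 (Matrix model).** *There are an open neighborhood $\mathcal U$ of $\bar h$ in $\mathbf X$ and analytic maps*
$$A:\mathcal U\to\mathbf D,\qquad v_i:\mathcal U\to W^{2,p}(\Omega)\cap W^{1,p}_0(\Omega)\quad(1\le i\le n)$$
*such that every $h\in\mathcal U\cap\mathbf X^\infty$ is a membrane with gap $n$, and:*

*(i) the functions $u_i=v_i(h)\circ h^{-1}$ form an orthonormal basis of the sum of the eigenspaces of $\mu_1(h),\dots,\mu_n(h)$, on which $G$ acts by matrices independent of $h$;*

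*(ii) $-\Delta u_i=\sum_jA_{ij}(h)u_j$, and distinct blocks of $A(h)$ have disjoint spectra.*

*Moreover, $a_i(h)=(\partial_\nu u_i)\circ h$ defines an analytic map from $\mathcal U$ to $C(\partial\Omega)$.*

**Proof.** Put $L_hv=-(\Delta(v\circ h^{-1}))\circ h$. The second-order coefficients of $L_h$ are rational in $Dh$. The first-order coefficients are linear in $D^2h$ and rational in $Dh$. Since $W^{2,p}\subset C^1$, the map $h\mapsto L_h$ is analytic near $\bar h$, with values in the bounded operators from $W^{2,p}\cap W_0^{1,p}$ to $L^p$.

For smooth $h$, the operator $z-L_h$ is invertible exactly when $z$ is not a Dirichlet eigenvalue of $\Omega_h$, by the $L^p$ theory [5, Chapter 9]. Integrate its inverse over small disjoint circles around the eigenvalues of $V_1,\dots,V_L$. This gives Riesz projections $P_l(h)$, analytic in $h$ and of constant rank.

Apply $P_l(h)$ to the pulled-back basis of $V_l$. Then multiply by the inverse square root of the Gram matrix, taken for the measure $|\det Dh|\,dx$. This defines the $v_i(h)$, and $A(h)$ is defined by $L_hv_i=\sum_jA_{ij}v_j$. All these operations commute with $G$.

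For smooth $h$, properties (i) and (ii) follow from self-adjointness and from the continuity of each $\mu_j$ in the $C^1$ norm, a consequence of the min-max formula. By density, $A(h)\in\mathbf D$ for all $h\in\mathcal U$. Finally, $a_i(h)$ is an analytic expression in the boundary values of $Dh$ and $\nabla v_i(h)$. ∎

We identify $\partial\Omega$ with $\partial\Omega_h$ through $h$ when convenient. Let $h\in\mathcal U\cap\mathcal E$, and let $\theta$ be a smooth equivariant vector field on $\overline{\Omega_h}$. A dot denotes the derivative at $h$ in the direction $\theta\circ h$. Put
$$u_i'=\dot v_i\circ h^{-1}-\theta\cdot\nabla u_i .$$

**Lemma 2.5 (First variation).** *We have*
$$-\Delta u_i'=\sum_j\big(A_{ij}u_j'+\dot A_{ij}u_j\big)\ \text{ in }\Omega_h,\qquad u_i'=-(\theta\cdot\nu)\,a_i\ \text{ on }\partial\Omega_h,\tag{2.1}$$
*and $\dot a_i=\partial_\nu u_i'$ at boundary points outside the support of $\theta$. If $\bar h$ is transversal, then $A:\mathcal U\to\mathbf D$ is a submersion at $\bar h$.*

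**Proof.** Inside $\Omega_h$, the function $u_i'$ is the derivative of $u_i$ at a fixed point. So the equation in (2.1) follows by differentiating (ii) in the sense of distributions. The boundary value comes from $\dot v_i=0$ on $\partial\Omega$. The formula for $\dot a_i$ holds because the map does not move outside the support of $\theta$.

At $\bar h$ the blocks of $A$ are scalar. Multiply (2.1) by a function $u_j$ from the same block as $u_i$. Green's formula gives Hadamard's formula
$$\dot A_{ij}=-\int_{\partial\Omega_{\bar h}}(\theta\cdot\nu)\,a_ia_j .$$
Suppose that $Q\in\mathbf D$ is orthogonal to the range of $DA(\bar h)$. The function $\langle Qa,a\rangle$ is $G$-invariant, and $\theta\cdot\nu$ can be any smooth invariant function. Hence $\langle Qa,a\rangle=0$, so $Q$ is a relation and must vanish. ∎

## 3 Relations along manifolds of finite codimension

Throughout this section, $\mathcal U$, $A$ and $a$ are those of Lemma 2.4, and $\mathcal N\subset\mathcal U$ is an analytic submanifold of finite codimension. A *field of relations* on $\mathcal N$ is an analytic map $Q:\mathcal N\to\mathbf D$ such that
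$$[A(h),Q(h)]=0\quad\text{and}\quad\langle Q(h)a(h),a(h)\rangle=0\qquad\text{for all }h\in\mathcal N.\tag{3.1}$$
We shall prove that every such field is zero.

### 3.1 Flat pieces of boundary

**Lemma 3.1 (Flattening inside $\mathcal N$).** *Let $x_0\in\partial\Omega$ be free. The membranes $h\in\mathcal N$ for which $\partial\Omega_h$ is flat near $h(x_0)$ are dense in $\mathcal N$.*

**Proof.** Let $\kappa$ be a smooth chart from a neighborhood of $x_0$ in $\overline\Omega$ onto a half-ball, with $\kappa(x_0)=0$. Let $\mathbf Y$ be the linear space of those $h\in\mathbf X^\infty$ for which $h\circ\kappa^{-1}$ is affine near $0$. A membrane in $\mathbf Y$ has flat boundary near $h(x_0)$.

We claim that $\mathbf Y$ is dense in $\mathbf X$. Given $h\in\mathbf X^\infty$, let $\ell$ be the first-order Taylor polynomial of $h\circ\kappa^{-1}$ at $0$. Let $\chi$ be a cutoff function equal to one near $0$, and put
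$$e_\delta=\chi(\kappa/\delta)\,(h-\ell\circ\kappa).$$
The derivatives of $e_\delta$ up to order two are bounded uniformly in $\delta$, and its support has volume $O(\delta^d)$. So $e_\delta\to0$ in $W^{2,p}$. Since $x_0$ is free, $h-\sum_{g\in G}g\circ e_\delta\circ g^{-1}$ belongs to $\mathbf Y$ for small $\delta$. This proves the claim.

Now let $F=0$ be a local equation of $\mathcal N$ at a point $h_1$. By density, there is a finite-dimensional space $W\subset\mathbf Y$ on which $DF(h_1)$ is bijective. The implicit function theorem gives a continuous map $w$ into $W$ with $w(h_1)=0$ and $F(y+w(y))=0$ for $y$ near $h_1$. Let $y\to h_1$ within $\mathbf Y$. The points $y+w(y)$ lie in $\mathcal N\cap\mathbf Y$ and tend to $h_1$. ∎

Let $\Gamma$ be a flat open ball in $\partial\Omega_h$. An eigenfunction extends across $\Gamma$ by odd reflection, so its normal derivative is analytic on $\Gamma$. If this derivative vanishes on $\Gamma$, then the eigenfunction has zero Cauchy data there, and it vanishes on the connected set $\Omega_h$. Thus:

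$$\text{on each eigenspace, the map }u\mapsto\partial_\nu u|_\Gamma\text{ is injective.}\tag{3.2}$$

### 3.2 An identity between Bessel functions

Put $\beta=(-1)^d d/2$, and define the entire function $b$ by
$$b(t^2)=t^{-\beta}J_\beta(t).$$
Note that $b(0)\ne0$. For $\mu>0$, set $\gamma_\mu=\mu^{d/2}$ if $d$ is even, and $\gamma_\mu=1$ if $d$ is odd.

**Proposition 3.2 (Cancellation of the singularity).** *Let $h\in\mathcal N$ be a membrane whose boundary is flat near $h(x_0)$, where $x_0$ is free. Let $\Pi_\mu$ be the spectral projections of $A(h)$. There is a flat ball $\Gamma$ centered at $h(x_0)$ such that every field of relations $Q$ on $\mathcal N$ satisfies*
$$\sum_\mu\gamma_\mu\,\big\langle Q(h)\Pi_\mu a(x),a(y)\big\rangle\;b\big(\mu|x-y|^2\big)=0\qquad(x,y\in\Gamma).\tag{3.3}$$

**Proof.** After a constant orthogonal change of the basis $(u_i)$, we may assume that $A(h)$ and $Q(h)$ are diagonal, with entries $\mu_i$ and $\varepsilon_i$.

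Write $D=\Omega_h$. Choose Euclidean coordinates $z=(z',z_d)$ centered at $h(x_0)$ and a radius $\rho$ such that $D\cap B_{3\rho}=\{z_d>0\}\cap B_{3\rho}$ and the images of $B_{3\rho}$ under $G$ are disjoint. Put $\Gamma=B_\rho\cap\{z_d=0\}$.

*Step 1: linearization.* Fix a smooth function $\eta$ supported in $(-\rho,\rho)$ with $\eta(0)=1$. For $\phi\in C_c^\infty(\Gamma)$, let $\theta_\phi$ be the equivariant vector field that equals $-\phi(z')\eta(z_d)e_d$ in $B_{3\rho}$ and vanishes outside the images of this ball. On $\Gamma$ we have $\theta_\phi\cdot\nu=\phi$.

Let $\Phi$ be the space of those $\phi$ for which $\theta_\phi\circ h$ is tangent to $\mathcal N$ and
$$\dot Q=0,\qquad \dot A=0,\qquad \int_D u_i'u_j=0\quad(1\le i,j\le n).$$
These are finitely many linear conditions, so $\Phi$ has finite codimension, say $r$. For $\phi\in\Phi$, Lemma 2.5 gives $(\Delta+\mu_i)u_i'=0$. Differentiating (3.1) gives
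$$\sum_i\varepsilon_i\,a_i(x)\,\partial_\nu u_i'(x)=0\qquad(x\in\Gamma\setminus\operatorname{supp}\phi).\tag{3.4}$$

*Step 2: the kernel.* A fundamental solution of $\Delta+\mu$ is
$$E_\mu(z)=\frac14\Big(\frac{\sqrt\mu}{2\pi|z|}\Big)^{d/2-1}Y_{d/2-1}(\sqrt\mu\,|z|),$$
where $Y$ is the Bessel function of the second kind. Let $\chi$ be a cutoff function supported in $B_{3\rho}$ and equal to one on $B_{2\rho}$. For $x\in\Gamma$, put
$$w^0=-2\chi\,\partial_dE_{\mu_i}(\cdot-x).$$
This function vanishes on $\partial D\setminus\{x\}$, and $(\Delta+\mu_i)w^0$ extends smoothly to $\overline D$.

By the Fredholm alternative, there is $w^1\in C^\infty(\overline D)$, zero on $\partial D$, such that $w_{i,x}=w^0+w^1$ has the following property: $(\Delta+\mu_i)w_{i,x}$ belongs to the eigenspace of $\mu_i$.

Take $\phi\in\Phi$ with $x\notin\operatorname{supp}\phi$. Apply Green's formula to $u_i'$ and $w_{i,x}$ on $D\setminus B(x,\delta)$, and let $\delta\to0$. The volume integral tends to zero, because $u_i'$ is orthogonal to all the $u_j$.

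Near $x$, the odd extension $U$ of $u_i'$ solves the Helmholtz equation. Differentiating Green's representation formula for $U$ gives
$$\partial_dU(x)=\int_{\partial B(x,\delta)}\big(U\,\partial_rW-W\,\partial_rU\big),\qquad W=-\partial_dE_{\mu_i}(\cdot-x).$$
The integrand is even in $z_d$. Hence $w^0$ contributes $\partial_du_i'(x)$ on the half-sphere, while the contribution of $w^1$ tends to zero. We obtain
$$\partial_du_i'(x)=\int_{\partial D}u_i'\,\partial_\nu w_{i,x}.$$

Insert the boundary values (2.1) and use (3.4). This gives
$$\int_\Gamma K(x,y)\phi(y)\,dy=0\qquad(\phi\in\Phi,\ x\in\Gamma\setminus\operatorname{supp}\phi),\tag{3.5}$$
where
$$K(x,y)=\sum_i\varepsilon_ia_i(x)\sum_{g\in G}a_i(gy)\,\partial_\nu w_{i,x}(gy).$$
The terms with $g\ne\mathrm{id}$, and those coming from $w^1$, are smooth in $y$ on all of $\Gamma$.

On $\{z_d=0\}$, the second derivative $\partial_d^2$ of a radial function $f(|z|)$ equals $f'(|z|)/|z|$. Also $(t^{-\alpha}Y_\alpha(t))'=-t^{-\alpha}Y_{\alpha+1}(t)$. So, for a constant $c_d\ne0$ depending only on $d$,
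$$K(x,y)=c_d\sum_i\varepsilon_ia_i(x)a_i(y)\,k_{\mu_i}(|x-y|)+(\text{a smooth function of }y),\tag{3.6}$$
where $k_\mu(t)=\mu^{d/4}t^{-d/2}Y_{d/2}(\sqrt\mu\,t)$.

*Step 3: the singularity is removable.* We claim that $K(x,\cdot)$ extends smoothly across $x$ for all but at most $r$ points $x\in\Gamma$.

Suppose that $x^1,\dots,x^{r+1}$ are distinct exceptional points. The functions $K(x^j,\cdot)$ define $r+1$ linear functionals on $C_c^\infty(\Gamma\setminus\{x^1,\dots,x^{r+1}\})$. By (3.5), they all vanish on a subspace of codimension at most $r$, so they are linearly dependent. Thus one of them, say $K(x^1,\cdot)$, is a combination of the others. The others are smooth near $x^1$, a contradiction.

*Step 4: the coefficient of the singularity.* The expansions of $Y_{d/2}$ [13, §§10.2, 10.8] give, for $t>0$,
$$k_\mu(t)=\begin{cases}\pm\,t^{-d}\,b(\mu t^2)&\text{if $d$ is odd},\\[2pt] \frac2\pi\,\mu^{d/2}\,b(\mu t^2)\log t+t^{-d}f_\mu(t^2)&\text{if $d$ is even},\end{cases}$$
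where $f_\mu$ is entire and the sign depends only on $d$.

Let $S(x,y)$ be the left side of (3.3). Fix a non-exceptional $x$ and a unit vector $e$ parallel to $\Gamma$. The function $s(t)=S(x,x+te)$ is analytic.

Multiply (3.6) by $t^d$ along the line $y=x+te$. By Step 3, the function $s(t)\operatorname{sgn}t$ for odd $d$, or $t^ds(t)\log|t|$ for even $d$, extends smoothly across $t=0$. A nonzero analytic function vanishes only to finite order, so this forces $s\equiv0$.

Hence $S(x,\cdot)=0$ on $\Gamma$. By continuity, this holds for every $x\in\Gamma$. ∎

### 3.3 Separation of the eigenvalues

**Theorem 3.3 (No persistent relations).** *Every field of relations on $\mathcal N$ is identically zero.*

**Proof.** Let $Q$ be such a field. By Lemma 3.1, it suffices to prove that $Q(h)=0$ for the membranes $h$ of Proposition 3.2.

*Case $d\ge3$.* Diagonalize $A(h)$ and $Q(h)$ as before. Then (3.3) reads
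$$\sum_i\varepsilon_i\gamma_{\mu_i}\,a_i(x)a_i(y)\,b(\mu_i|x-y|^2)=0 .$$
By (3.2), the $a_i$ belonging to the same eigenvalue are linearly independent on $\Gamma$. Lemma 5.1 shows that all $\varepsilon_i$ vanish.

*Case $d=2$.* Here $\gamma_\mu=\mu$. Taking $x=y=h(x_0)$ in (3.3) gives
$$\big\langle A(h)Q(h)\,a(h)(x_0),\,a(h)(x_0)\big\rangle=0 .$$
The left side is continuous in $h$ and in $x_0$. By Lemma 3.1, it vanishes for every $h\in\mathcal N$ when $x_0$ is free. By the density of free points, it vanishes for every $x_0\in\partial\Omega$.

Thus $AQ$ is again a field of relations on $\mathcal N$. By induction, so is $A^jQ$ for every $j\ge0$. Applying Proposition 3.2 to these fields, we get
$$\sum_\mu\mu^{j+1}\,\big\langle Q(h)\Pi_\mu a(x),a(y)\big\rangle\,b(\mu|x-y|^2)=0\qquad(j\ge0).$$
By Vandermonde's determinant, each summand vanishes on $\Gamma\times\Gamma$. Since $b(0)\neq0$ and $a$ is analytic on $\Gamma$, it follows that $\langle Q(h)\Pi_\mu a(x),a(y)\rangle\equiv0$.

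By (3.2), the vectors $\Pi_\mu a(x)$, $x\in\Gamma$, span the range of $\Pi_\mu$. Hence $Q(h)\Pi_\mu=0$ for every $\mu$. ∎

## 4 Spectral manifolds of membranes

### 4.1 Proof of the transversality hypothesis

**Theorem 4.1 (Main result).** *For every $d\ge2$ and every finite group $G$, the set of membranes that are not transversal has infinite codimension in $\mathcal E$. For every $k$, a generic $k$-parameter family consists only of transversal membranes.*

**Proof.** For each $n$, the membranes with gap $n$ are covered by countably many neighborhoods $\mathcal U$ of Lemma 2.4, since $\mathbf X$ is separable. Fix one of them. For $h\in\mathcal U$, let $M(h)$ be the matrix of the nonnegative quadratic form
$$Q\longmapsto\big\|[A(h),Q]\big\|^2+\int_{\partial\Omega}\langle Qa(h),a(h)\rangle^2\qquad(Q\in\mathbf D),$$
where the norm is that of Frobenius. The function $F=\det M$ is analytic on $\mathcal U$.

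A matrix commuting with $A(h)$ is block-diagonal, by Lemma 2.4(ii). So $F$ vanishes at every membrane of $\mathcal U$ that has a nonzero relation of order $n$.

Suppose that $F$ vanishes on an analytic submanifold $\mathcal N$ of finite codimension. On the open subset of $\mathcal N$ where the rank of $M$ is largest, the kernels of $M$ form an analytic vector bundle of positive rank. A local nonvanishing section of this bundle is a nonzero field of relations. This contradicts Theorem 3.3.

By Lemma 5.2, the zero set of $F$ is therefore covered, for each $r$, by countably many analytic submanifolds of codimension $r$. This proves the first assertion.

For the second, take $r=k+1$ and apply Lemma 5.3. A $k$-parameter family transversal to a submanifold of codimension $k+1$ does not meet it. ∎

### 4.2 Multiplicities and symmetry

A *pattern* is a finite list of disjoint intervals $I_1,\dots,I_s$ of positive integers. A membrane *has this pattern* if each $I_l$ is exactly the set of indices of one eigenvalue. We denote the corresponding eigenspaces by $V_1,\dots,V_s$.

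**Theorem 4.2 (Arnold's count).** *The membranes with a given pattern form, around each transversal one, an analytic manifold of codimension*
$$\sum_{l=1}^s\big(\dim\mathbf S_G(V_l)-1\big).\tag{4.1}$$
*For a generic $k$-parameter family and every pattern, the interior parameters at which the pattern occurs form, around each of them, a submanifold of $T$ of codimension (4.1). Every member of such a family satisfies*
$$\sum_V\big(\dim\mathbf S_G(V)-1\big)\le k,\tag{4.2}$$
*where the sum runs over all its eigenspaces.*

**Proof.** Let $\bar h$ be transversal and have the pattern. Choose a gap $n$ beyond all the intervals. A membrane near $\bar h$ has the pattern exactly when the corresponding blocks of $A(h)$ are scalar. This condition defines a linear subspace of $\mathbf D$ of codimension (4.1). Since $A$ is a submersion at $\bar h$ by Lemma 2.5, the first assertion follows. The number (4.1) is locally constant by Lemma 2.4(i).

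There are countably many patterns. For each, countably many of these local manifolds cover the transversal membranes having that pattern. By Theorem 4.1 and Lemma 5.3, a generic family contains only transversal membranes and is transversal to all these manifolds.

This gives the second assertion. It also shows that (4.1) is at most $k$ for every pattern that occurs, which is (4.2). ∎

For trivial $G$, formula (4.1) is (1.2). So a generic family needs five parameters to exhibit a triple eigenvalue. It needs four to exhibit two double eigenvalues at once, however far apart they lie in the spectrum.

**Corollary 4.3 (Generic irreducibility).** *For every finite group $G$, all Dirichlet eigenspaces of a generic $G$-invariant membrane are irreducible real representations of $G$.*

**Proof.** Take $k=0$ in (4.2). Then $\mathbf S_G(V)$ consists of scalars for every eigenspace $V$. The orthogonal projection onto an invariant subspace of $V$ is therefore zero or the identity. ∎

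### 4.3 Lift of locally symmetric manifolds

**Theorem 4.4 (Spectral manifolds of membranes).** *Let $G$ be trivial, and let $\mathcal M$ be a locally symmetric $C^\infty$ submanifold of $\mathbf R^n$. The set*
$$\mathcal S(\mathcal M)=\big\{h\in\mathcal E:\ \mu_n(h)<\mu_{n+1}(h),\ \ (\mu_n(h),\dots,\mu_1(h))\in\mathcal M\big\}$$
*is a $C^\infty$ manifold of codimension $c(\mathcal M)$ around each of its transversal points. For a generic $k$-parameter family $H$, the interior parameters $t$ with $H_t\in\mathcal S(\mathcal M)$ form a submanifold of $T$ of codimension $c(\mathcal M)$, possibly empty.*

**Proof.** Let $\bar h\in\mathcal S(\mathcal M)$ be transversal. Near $\bar h$, the set $\mathcal S(\mathcal M)$ is the trace on $\mathcal E$ of $A^{-1}(\lambda^{-1}(\mathcal M))$.

By Theorem 1.1, $\lambda^{-1}(\mathcal M)$ is a submanifold of codimension $c(\mathcal M)$. It contains the orthogonal orbit of $A(\bar h)$. The tangent space to this orbit consists of the symmetric matrices with zero diagonal blocks, and is thus a complement of $\mathbf D$ in $\mathbf S^n$.

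By Lemma 2.5, the range of $DA(\bar h)$ is $\mathbf D$. So $A$ is transversal to $\lambda^{-1}(\mathcal M)$ at $\bar h$, which proves the first assertion. The second follows as in Theorem 4.2. ∎

**Remark 4.5 (Scope of the results).**

(i) The statements on families apply within any open class of membranes, for instance those whose boundary has positive principal curvatures.

(ii) We do not claim that a given pattern or spectrum occurs. Dirichlet eigenvalues obey universal inequalities, so $\mathcal S(\mathcal M)$ may be empty.

(iii) Neumann conditions and symmetry groups of positive dimension are not treated here.

## 5 Appendix: Three auxiliary lemmas

The first lemma was used in Theorem 3.3. The function $b$ is that of Section 3.2.

**Lemma 5.1 (Independence of Bessel kernels).** *Let $d\ge3$, and let $a_1,\dots,a_m$ be analytic functions on an open ball $\Gamma\subset\mathbf R^{d-1}$. Let $\mu_1,\dots,\mu_m>0$, and assume that the $a_i$ sharing the same value of $\mu_i$ are linearly independent. If*
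$$\sum_ic_i\,a_i(x)a_i(y)\,b(\mu_i|x-y|^2)=0\qquad(x,y\in\Gamma),$$
*then all $c_i$ vanish.*

**Proof.** Suppose not. Discarding terms, we may assume that every $c_i$ is nonzero. After a translation, we may also assume that $\zeta(y)=y_1+\mathrm iy_2$ has argument in $(-\pi/4,\pi/4)$ on $\Gamma$.

Put $I_\mu=\{i:\mu_i=\mu\}$. Choose points $y^1,\dots,y^m\in\Gamma$ such that:

- the numbers $\sigma_j=\operatorname{Re}\sqrt{\zeta(y^j)}$ are distinct;
- every minor $\det\big(a_i(y^j)\big)_{i\in I_\mu,\,j\in J}$ with $|J|=|I_\mu|$ is nonzero.

This is possible because each of these finitely many conditions excludes only the zeros of a nonzero analytic function on $\Gamma^m$.

For $x\in\mathbf C^{d-1}$, write $(x-y)^2=\sum_k(x_k-y_k)^2$, and consider the entire function
$$\Theta(x)=\det\Big(a_i(y^j)\,b\big(\mu_i(x-y^j)^2\big)\Big)_{i,j}.$$
By hypothesis, $\Theta(x)=0$ at every $x\in\Gamma$ where some $a_i(x)\neq0$. These points form a nonempty open subset of $\mathbf R^{d-1}$, so $\Theta\equiv0$.

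Now take $x=t(1,\mathrm i,0,\dots,0)$ with $t\to+\infty$. This is where $d\ge3$ is used. We have
$$(x-y)^2=-2t\zeta(y)+|y|^2 .$$
The asymptotic formula for modified Bessel functions [13, §10.40] gives
$$b(-w)\sim(2\pi)^{-1/2}\,w^{-\beta/2-1/4}\,e^{\sqrt w}\qquad(w\to\infty,\ |\arg w|\le\pi/2).$$
Therefore
$$\log\big|b\big(\mu(x-y^j)^2\big)\big|=\sqrt{2t\mu}\;\sigma_j+O(\log t).$$

Expand $\Theta(x)$ by Laplace's rule along the groups of rows $I_\mu$. There is one term for each partition $(J_\mu)$ of the columns with $|J_\mu|=|I_\mu|$. That term is a nonzero constant times $\prod_\mu\prod_{j\in J_\mu}b(\mu(x-y^j)^2)$. The logarithm of its modulus is
$$\sqrt{2t}\,\sum_\mu\sqrt\mu\sum_{j\in J_\mu}\sigma_j+O(\log t).$$
Since the $\sigma_j$ are distinct, the rearrangement inequality shows that exactly one partition maximizes the double sum. Its term dominates all the others. So $\Theta(x)\neq0$ for large $t$, a contradiction. ∎

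The remaining two lemmas are standard arguments, given in the form needed above.

**Lemma 5.2 (Analytic zero sets).** *Let $F$ be an analytic function on an open subset $\mathcal U$ of a separable Banach space. Assume that $F$ vanishes identically on no analytic submanifold of finite codimension. Then, for every $r$, the zero set of $F$ is covered by countably many analytic submanifolds of codimension $r$.*

**Proof.** We use induction on $r$, starting from $\mathcal U$ itself. Let $\mathcal N$ be one of the submanifolds obtained at stage $r$. Cover it by countably many analytic charts onto balls of Banach spaces, and work in one of them.

By assumption, $F$ is not identically zero on the ball. So at each zero $z$, some derivative $\partial_{w_1}\cdots\partial_{w_j}F(z)$ is nonzero, with the $w_i$ taken from a fixed countable dense set of directions. If $j\ge1$ is minimal, then $z$ belongs to
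$$\big\{\partial_{w_2}\cdots\partial_{w_j}F=0,\ \ \partial_{w_1}\cdots\partial_{w_j}F\ne0\big\}.$$
This set is an analytic hypersurface of $\mathcal N$, and there are only countably many such sets. ∎

**Lemma 5.3 (Transversality of generic families).** *Given countably many $C^\infty$ submanifolds of $\mathbf X$ of finite codimension, a generic $k$-parameter family is transversal to all of them.*

**Proof.** By separability and the density of $\mathbf X^\infty$, each submanifold is a countable union of sets $C$, closed in $\mathbf X$, with the following property. On an open set $\mathcal O\supset C$, the submanifold has an equation $F=0$, and there is a finite-dimensional space $W\subset\mathbf X^\infty$ on which $DF$ is surjective at every point of $\mathcal O$.

Consider the families that are transversal to the submanifold at every $t$ with $H_t\in C$. They form an open set, because $T$ is compact.

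They also form a dense set. Indeed, given $H$, the map $(t,w)\mapsto F(H_t+w)$, with $w\in W$, is a submersion wherever $H_t+w\in\mathcal O$. By the parametric form of Sard's theorem, $H+w$ has the required property for almost every small $w$.

Intersecting over all the sets $C$ gives a residual set. ∎
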